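\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\bP}{\bar\Phi}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\esup}{ess\,sup}
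\allowdisplaybreaks

\title{Invariant measures, Fourier's law and Gaussian fluctuations for conservative SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The large-scale behaviour of uniformly parabolic, nonlinear conservative SPDEs is determined in every dimension, for noise that is of order one on the scale of its correlation length. On the whole space, the invariant measures are classified without assuming translation invariance, and the optimal rate of relaxation from constant data is found. On bounded domains, the invariant measure is shown to be in local equilibrium, to obey Fourier's law with a renormalized diffusivity, and to have Gaussian fluctuations with the long-range correlations predicted by fluctuating hydrodynamics. The central limit theorem also holds along time-dependent profiles. No reversibility, self-duality or formula for an invariant measure is needed.
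\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the invariant measures of the conservative SPDE
\begin{equation}\label{intro}
\partial_t\rho=\Delta\Phi(\rho)-\sqrt\eps\,\nabla\cdot\big(\sigma(\rho)\,q_\delta*\xi\big)
\end{equation}
in dimension $d\ge1$. Here $\xi$ is an $\R^d$-valued space-time white noise and $q_\delta$ is a mollifier at scale $\delta$. The coefficients are $C^1$ with bounded derivatives, $\sigma$ is bounded, and the equation is stochastically coercive.

Fehrman, Gess and Gvalani \cite{FGG} developed an ergodic theory for equations of this type on the torus. For fixed $\eps$ and $\delta$, they obtained a unique invariant measure for each value of the mass, and strong mixing. The equation is meant as a model of non-equilibrium statistical mechanics, and the basic questions of that subject concern large systems \cite{BLR,Spo}. What are the stationary states in infinite volume? Is a system between reservoirs locally in one of these states, and does it obey Fourier's law? Are its fluctuations Gaussian, with long-range correlations? We answer these questions for \eqref{intro}.

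An equation with a fixed noise on a domain of size $1/\delta$ becomes, after diffusive rescaling, equation \eqref{intro} on a domain of size one with
\begin{equation}\label{critical}
\eps=\delta^d .
\end{equation}
The same relation holds if $1/\eps$ is a number of particles and $\delta$ is the distance between them. We assume \eqref{critical} throughout. Under this scaling the solution oscillates with amplitude of order one as $\delta\to0$, so that it cannot be expanded around a deterministic profile. The entropy methods used for particle systems start from an explicit family of invariant measures, and none is known here.

Our first result describes the system in infinite volume. Let $\cX$ be the set of all $\rho\in L^2_{\rm loc}(\R^d)$ with $\sup_{R\ge1}R^{-d}\int_{B_R}\rho^2<\infty$.

\begin{theorem}[see Theorems \ref{thm:U} and \ref{thm:class}, and Corollary \ref{cor:white}]
Consider \eqref{intro} on $\R^d$ with $\eps=\delta=1$, under Assumptions \ref{ass:noise} and \ref{ass:coef}. For every $m\in\R$ there is exactly one space-time stationary solution $U^m$ with mean $m$ which is a function of the past of the noise. The solution $\rho$ started from the constant $m$ satisfies
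\[
\frac1T\int_T^{2T}\E|\rho(t,x)-U^m(t,x)|^2\dd t\le CT^{-d/2},
\]
and this rate is optimal whenever $\sigma(m)\ne0$. The invariant probability measures carried by $\cX$ are exactly the mixtures of the laws $\mu_m$ of $U^m(0,\cdot)$.
\end{theorem}

The stationary solutions define an effective nonlinearity and an effective mobility,
\begin{equation}\label{eff}
\bP(m)=\E\,\Phi(U^m(0,0)),\qquad \chi(m)=\E\big|(q*\sigma(U^m))(0,0)\big|^2 .
\end{equation}
We show that $\bP$ is $C^1$ and uniformly increasing. In general $\bP'\neq\Phi'$. These two functions govern the macroscopic behaviour.

\begin{theorem}[see Theorems \ref{thm:hydro} and \ref{thm:clt}]
Let $\rho^\delta$ solve \eqref{intro}--\eqref{critical} on $\R^d$, on $\T^d$ or on a bounded domain, with convergent deterministic initial data. Then $\rho^\delta$ converges weakly to the solution of $\partial_tu=\Delta\bP(u)$. In every dimension, the finite-dimensional distributions of $\delta^{-d/2}(\rho^\delta-\E\rho^\delta)$ converge to those of the solution of
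\begin{equation}\label{OU}
\partial_tY=\Delta\big(\bP'(u)Y\big)-\nabla\cdot\big(\sqrt{\chi(u)}\,\xi\big).
\end{equation}
\end{theorem}

The third result concerns non-equilibrium steady states.

\begin{theorem}[see Theorems \ref{thm:ness} and \ref{thm:clt}, and Corollary \ref{cor:long}]
Let $D\subset\R^d$ be bounded, open and connected, and impose the boundary condition $\Phi(\rho)=\Psi$ for a harmonic function $\Psi$. Then \eqref{intro} has a unique invariant measure. As $\delta\to0$, it concentrates on the profile $u_*=\bP^{-1}(\Psi)$, and on the scale $\delta$ around a point $x$ it approaches $\mu_{u_*(x)}$. Its fluctuations converge to the stationary solution of \eqref{OU} with $u=u_*$. The limit has correlations at macroscopic distances unless $\chi$ is an affine function of $\bP$ on the range of $u_*$.
\end{theorem}

\begin{example}[Regularized Dean--Kawasaki and exclusion equations]
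Let $\sigma\in C^1_b(\R)$. The Stratonovich equation
\[
\partial_t\rho=\Delta\rho-\delta^{d/2}\nabla\cdot(\sigma(\rho)\circ q_\delta*\xi)
\]
has the It\^o form \eqref{intro} with $\Phi'=1+\frac12\|q\|^2_{L^2}(\sigma')^2$. It satisfies our assumptions, however large $\sigma$ is. This is the equation to which the ergodic theorem of \cite{FGG} is applied. If $\sigma$ vanishes at $0$ and $1$ and is positive in between, then the same is true of $\chi$. A steady state whose profile has range $(0,1)$ then has long-range correlations.
\end{example}

The proofs start from a contraction in $H^{-1}$ whose constants do not depend on $\delta$. By duality it controls the integrand in the martingale representation of $\ip{\rho_t}\varphi$, and this gives a variance bound on the scale of the central limit theorem. The variance bound controls the low frequencies of the difference of two solutions, and the contraction damps the high ones. Together they yield $U^m$ and the optimal rate. We then glue stationary solutions to homogenize both the equation and its linearization. The integrand in the martingale representation is the adjoint of the linearized flow, so its \emph{qualitative} convergence implies the central limit theorem. This is why the dimension plays no role. Finally, a Kato inequality turns local equilibrium on average into local equilibrium near a given point, and this removes translation invariance from the classification.

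The square root $\sigma(\rho)=\sqrt\rho$, degenerate diffusions and the drift terms of \cite{FGG} are not covered. Fluctuations are centred at their mean, and we do not estimate the rate at which $\E\rho^\delta$ approaches $u$.

\subsection{Overview of the literature}

Well-posedness of \eqref{intro} with irregular coefficients is due to Fehrman and Gess, on the torus \cite{FG24} and on the whole space \cite{FG26}. After \cite{FGG}, Popat and Wu \cite{PW} proved ergodicity for square-root coefficients under Dirichlet conditions. These ergodic theorems concern a fixed noise on a bounded domain. In infinite volume, Dunlap, Graham and Ryzhik \cite{DGR} classified the space-time stationary solutions of the Burgers equation on the line with additive noise. For more general fluxes on the line, it is shown in \cite{DDGLR} that there are infinitely many extremal ones, and at most one for each mean. Our classification is an analogue of the theorem of Liggett and Spitzer for symmetric exclusion \cite[Chapter VIII]{Lig}, which rests on self-duality. The rate $t^{-d/2}$ for reversible zero-range processes in equilibrium is in \cite{JLQY}.

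Central limit theorems for \eqref{intro} were proved by Dirr, Fehrman and Gess \cite{DFG} and by Clini and Fehrman \cite{CF}. They allow square-root coefficients, but need $\eps$ to be much smaller than $\delta^d$. The solution then converges strongly and the limit has the coefficients $\Phi$ and $\sigma^2$. For particle systems with a nonlinear hydrodynamic equation, non-equilibrium fluctuations were obtained by Chang and Yau \cite{CY} in $d=1$, and by Jara and Menezes \cite{JM} and Landim and Sethuraman \cite{LS} in $d\le3$. The case $d\ge4$ is listed as open in \cite{LS}. Long-range correlations in steady states were derived by Spohn \cite{Spo}, and the corresponding limit theorem for symmetric exclusion is in \cite{LMO}. The condition for their absence was discussed at the macroscopic level in \cite{BDGJL}.

Several ingredients are adapted from other settings. The variational theory in $H^{-1}$ is classical for stochastic porous media equations \cite{KR,LR}, and a variational treatment of regularized Dean--Kawasaki equations is in \cite{DKP}. The use of an energy contraction to study stationary states goes back to Funaki and Spohn \cite{FS}. Cardaliaguet, Dirr and Souganidis \cite{CDS} proved a law of large numbers for a continuum version of their model with additive noise, and Lemma \ref{lem:glue} is a variant of the piecewise correctors used there. Deducing Gaussian fluctuations from the homogenization of a linearized operator is the idea of Naddaf and Spencer \cite{NS} and of Giacomin, Olla and Spohn \cite{GOS}, who treat reversible gradient models in equilibrium. That linearization commutes with homogenization was shown for elliptic equations in \cite{AFK}. Malliavin calculus was used for central limit theorems for the stochastic heat equation in \cite{HNV}. We also use Bismut's integration by parts \cite{Bis} and the Fourier splitting argument of Nash and Schonbek \cite{Sch}.

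\section{Stability in \texorpdfstring{$H^{-1}$}{H-1} for SPDEs with conservative noise}

This section contains the assumptions, a stability estimate which is uniform in $\delta$, and a Kato inequality.

The domain $D$ is $\R^d$, the unit torus $\T^d$, or a bounded open subset of $\R^d$. We write $\Delta$ for the self-adjoint Laplacian on $L^2(D)$, with Dirichlet conditions in the last case, and $\|\cdot\|$ for the norm of $L^2(D)$. The spaces $H^r$ are defined by the norms $\|w\|_r=\|(1-\Delta)^{r/2}w\|$, so that $H^1=H^1_0(D)$ on a bounded domain. We also set
\[
|w|_{-1}^2=\lim_{\kappa\downarrow0}\ip w{(\kappa-\Delta)^{-1}w}\in[0,\infty].
\]
If $|w|_{-1}<\infty$, then $|\ip w\varphi|\le|w|_{-1}\|\nabla\varphi\|$ and $\lambda_1|w|_{-1}^2\le\|w\|^2$. Here $\lambda_1=0$ on $\R^d$, and otherwise $\lambda_1$ is the smallest positive eigenvalue of $-\Delta$.

\begin{assumption}\label{ass:noise}
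The space $(\Omega,\cF,\PP)$ is the canonical space of an $\R^d$-valued white noise $\xi$ on $\R\times\R^d$, with completed natural filtration $(\cF_t)_{t\in\R}$ and shifts $\tau_{t,x}$. The kernel $q\in C_c^\infty(\R^d)$ is even and nonnegative with $\int q=1$. We set $q_\delta=\delta^{-d}q(\cdot/\delta)$, $Q=q*q$ and $F_1=Q(0)$.
\end{assumption}

Let $W^\delta$ be the Wiener process with time derivative $\delta^{d/2}q_\delta*\xi$. It can be written as $W^\delta=\sum_kf_kB^k$, with independent Brownian motions $B^k$ and smooth vector fields $f_k$ such that
\[
\sum_kf_k(x)\otimes f_k(y)=Q\Big(\frac{x-y}\delta\Big)\,{\rm Id}.
\]
On the torus we use the periodic extension of $\xi|_{\R\times(0,1)^d}$ and take $\delta$ so small that $q_\delta$ is supported in $B_{1/4}$. This noise agrees with the one on $\R^d$ on any compact subset of $(0,1)^d$, once $\delta$ is small. In all cases the martingale $\int\ip K{\dd W^\delta}$ has quadratic variation
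\begin{equation}\label{qv}
\delta^d\int\|q_\delta*K\|_{L^2}^2\dd s\le\delta^d\int\|K\|^2\dd s,
\end{equation}
where $K$ is extended by zero outside a bounded domain.

\begin{assumption}\label{ass:coef}
The functions $\Phi,\sigma$ belong to $C^1(\R)$, and there are $0<\lambda\le\Lambda$ such that
\[
|\Phi'|,\ |\sigma|,\ |\sigma'|\le\Lambda\qquad\text{and}\qquad\Phi'-\frac{F_1}2(\sigma')^2\ge\lambda .
\]
On a bounded domain, $\Psi\in L^2(D)$ is a harmonic function. On $\R^d$ and $\T^d$, $\Psi=0$.
\end{assumption}

The lower bound is the stochastic coercivity condition of \cite[Section 3]{FGG}. Both assumptions are in force from now on, and constants do not depend on $\delta$ unless we say so. The equation is
\begin{equation}\label{spde}
\dd\rho=\Delta(\Phi(\rho)-\Psi)\dd t-\nabla\cdot(\sigma(\rho)\dd W^\delta).
\end{equation}
On a bounded domain, the Dirichlet Laplacian encodes the boundary condition $\Phi(\rho)=\Psi$.

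A pair of predictable random fields $(a,b)$ is \emph{admissible} if $|a|,|b|\le\Lambda$ and $a-\frac{F_1}2b^2\ge\lambda$. For such a pair we consider the linear equation
\begin{equation}\label{lin}
\dd w=(\Delta(aw)+r)\dd t-\nabla\cdot((bw+g)\dd W^\delta)+G\cdot\dd W^\delta ,
\end{equation}
and call it \emph{unforced} if $r,g,G$ vanish. Admissibility is a convex condition. The difference of two solutions $\rho,\rho'$ of \eqref{spde} therefore solves the unforced equation, with the admissible pair
\begin{equation}\label{quot}
(a,b)=\int_0^1(\Phi',\sigma')(\rho'+\theta(\rho-\rho'))\dd\theta .
\end{equation}

On $\R^d$ we use the weight $\omega(x)=(1+\gamma^2|x|^2)^{-d}$, where $\gamma>0$ is fixed so that $F_1\Lambda^2((1+d\gamma)^2-1)\le\lambda/2$. Note that $|\nabla\omega|\le d\gamma\omega$. On the other domains $\omega=1$. The spaces $H^r_\omega$ and $L^2_\omega=H^0_\omega$ have the norms $\|w\|_{r,\omega}=\|\omega w\|_r$.

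\begin{definition}
A \emph{solution} of \eqref{spde} or \eqref{lin} on $[t_0,T]$ is an adapted process in $L^2(\Omega;C([t_0,T];H^{-1}_\omega))\cap L^2(\Omega\times(t_0,T);L^2_\omega)$ which satisfies the integrated equation in $H^{-2}_\omega$. A solution on an unbounded interval is a solution on each compact subinterval.
\end{definition}

\begin{lemma}\label{lem:noise}
There are numbers $\eta_\delta\le F_1$ with $\eta_\delta\to0$ as $\delta\to0$ such that, for all $\kappa>0$, $g\in L^2(D)$ and $G\in L^2(D;\R^d)$,
\[
\sum_k\|(\kappa-\Delta)^{-1/2}\nabla\cdot(gf_k)\|^2\le F_1\|g\|^2,\qquad\sum_k\|G\cdot f_k\|_{-1}^2\le\eta_\delta\|G\|^2 .
\]
\end{lemma}

\begin{proof}
Let $D$ be $\R^d$ or $\T^d$, and write $Q(x/\delta)=\int e^{i\zeta\cdot x}\pi_\delta(\mathrm d\zeta)$. The measure $\pi_\delta$ is positive and has mass $F_1$. Since $|\hat q|\le1$, it is bounded by $\delta^d$ times Lebesgue measure, or counting measure on the torus. The covariance of the noise gives
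\[
\sum_k|\zeta\cdot\widehat{gf_k}(\zeta)|^2=|\zeta|^2(|\hat g|^2*\pi_\delta)(\zeta),\qquad\sum_k|\widehat{G\cdot f_k}|^2=|\hat G|^2*\pi_\delta .
\]
Both claims follow from Plancherel's theorem, with $\eta_\delta=\sup_{\zeta'}\int(1+|\zeta+\zeta'|^2)^{-1}\pi_\delta(\mathrm d\zeta)$. This number is at most $CR^d\delta^d+F_1R^{-2}$ for every $R\ge1$. If $D$ is bounded, extend $g$ and $G$ by zero. The negative norms on $D$ are dual to norms on $H^1_0(D)\subset H^1(\R^d)$, so they are bounded by those on $\R^d$.
\end{proof}

\begin{theorem}\label{thm:stab}
For every $\cF_0$-measurable initial datum in $L^2(\Omega;H^{-1}_\omega)$, equation \eqref{spde} has a unique solution. So does \eqref{lin}, for predictable $r,g,G$ for which the right-hand side below is finite, and
\begin{equation}\label{stab}
\begin{split}
&\sup_{t\le T}\E\|w_t\|^2_{-1,\omega}+\E\int_0^T\|w\|^2_{0,\omega}\\
&\qquad\le C_T\,\E\Big(\|w_0\|_{-1,\omega}^2+\int_0^T\|r\|_{-2,\omega}^2+\|g\|_{0,\omega}^2+\eta_\delta\|G\|_{0,\omega}^2\Big).
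\end{split}
\end{equation}
Solutions of the unforced equation satisfy
\begin{equation}\label{contr}
\E|w_t|_{-1}^2\le e^{-\lambda\lambda_1(t-s)}\,\E|w_s|_{-1}^2,\qquad s\le t .
\end{equation}
\end{theorem}

\begin{proof}
We use the variational theory \cite{KR}, \cite[Chapter 4 and Appendix E]{LR}. Let $V\subset H\subset V^*$ be Hilbert spaces. Suppose that the drift $\mathcal A$ and the diffusion $\mathcal B$ are predictable, square integrable at $0$, Lipschitz from $V$ to $V^*$ and to $\ell^2(H)$, and satisfy
\[
2\ip{\mathcal Az-\mathcal Az'}{z-z'}_H+\|\mathcal Bz-\mathcal Bz'\|_{\ell^2(H)}^2\le-\lambda\|z-z'\|_V^2+C\|z-z'\|_H^2 .
\]
Then there is a unique solution, and It\^o's formula holds for its squared norm. For deterministic autonomous coefficients the solution is unique in law and is a Markov process.

We apply this to $z=\omega w$ in the triple $L^2\subset H^{-1}\subset H^{-2}$. With $\ell=\nabla\omega/\omega$,
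\[
\omega\Delta(aw)=\Delta(az)-2\nabla\cdot(\ell az)+\frac{\Delta\omega}\omega az,\qquad\omega\nabla\cdot(bwf_k)=\nabla\cdot(bzf_k)-bz\,\ell\cdot f_k .
\]
Lemma \ref{lem:noise}, admissibility and the choice of $\gamma$ give
\begin{align*}
&2\ip{\omega\Delta(aw)}z_{H^{-1}}+\sum_k\|\omega\nabla\cdot(bwf_k)\|_{-1}^2\\
&\qquad\le-2\int az^2+C\|z\|\|z\|_{-1}+F_1(1+d\gamma)^2\|bz\|^2\le-\lambda\|z\|^2+C\|z\|_{-1}^2 .
\end{align*}
By \eqref{quot}, this proves existence and uniqueness for both equations. Estimate \eqref{stab} follows from It\^o's formula, Lemma \ref{lem:noise}, and the inequalities of Young and Gr\"onwall.

For \eqref{lin} the same argument works without the weight. If $\E|w_s|_{-1}^2<\infty$, an unforced solution therefore lies in the unweighted spaces. Let $n_\kappa=\E\ip w{(\kappa-\Delta)^{-1}w}$. Then
\[
n_\kappa'\le-2\lambda\E\|w\|^2+2\E\ip{aw}{\kappa(\kappa-\Delta)^{-1}w}\le-\lambda\E\|w\|^2+C\kappa n_\kappa .
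\]
Gr\"onwall's inequality and $\kappa\to0$ give $\E|w_t|_{-1}^2+\lambda\int_s^t\E\|w\|^2\le\E|w_s|_{-1}^2$. This holds between any two later times as well, and \eqref{contr} follows.
\end{proof}

The next lemma is a local, averaged form of the $L^1$-contraction used in \cite{FG24,FGG}.

\begin{lemma}[Kato inequality]\label{lem:kato}
Let $O\subset\R^d$ be open. Let $w$ be adapted and solve the unforced equation \eqref{lin} on $[0,T]\times O$ in the sense of distributions. Assume that $\E\int_0^T\!\int_Kw^2$ and $\E\int_Kw_0^2$ are finite for compact $K\subset O$. Then, for all nonnegative $\psi\in C_c^\infty([0,T)\times O)$,
\[
\E\ip{(w_0)_+}{\psi(0)}+\E\int_0^T\!\!\int w_+(\partial_t\psi+a\Delta\psi)\ge0 .
\]
In particular, solutions of \eqref{spde} on $\R^d$ with ordered initial data in $L^2_\omega$ remain ordered.
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty(O)$ equal one near the support of $\psi$, and extend $(a,b)$ by $(\lambda,0)$. Then $\phi w$ solves \eqref{lin} on $\R^d$ with $r=-2\nabla\cdot(aw\nabla\phi)+aw\Delta\phi$, $g=0$ and $G=bw\nabla\phi$. These terms vanish near the support of $\psi$. Let $w^n$ solve the equation with the same data and with spatial mollifications $(a^n,b^n)$ of the coefficients, which are admissible. The difference $w^n-\phi w$ has the forcing $r=\Delta((a^n-a)\phi w)$, $g=(b^n-b)\phi w$, so it tends to zero by \eqref{stab}. It is therefore enough to treat $w^n$, and we drop the index.

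For smooth coefficients the equation is coercive in the triple $H^1\subset L^2\subset H^{-1}$, because $\sum_k|f_k\cdot\nabla w|^2=F_1|\nabla w|^2$. Hence $w\in L^2(\Omega\times(0,T);H^1)$. Take convex $\theta_j\in C^2(\R)$ with $\theta_j=0$ on $(-\infty,0]$, $\theta_j'=1$ on $[1/j,\infty)$ and $\theta_j''\le2j$. In It\^o's formula for $\int\psi\theta_j(w)$, the terms containing $\theta_j''$ are
\[
\psi\theta_j''(w)\Big(-a|\nabla w|^2-w\nabla a\cdot\nabla w+\frac12\sum_k|bf_k\cdot\nabla w+w\nabla\cdot(bf_k)|^2\Big)\le C_{n,\delta}\,\psi\theta_j''(w)w^2\le\frac{2C_{n,\delta}}j\psi .
\]
The other drift terms converge to $\int w_+\partial_t\psi-\nabla(aw_+)\cdot\nabla\psi$ as $j\to\infty$. This proves the inequality. For the last claim, let $w$ be the difference, with $w_0\le0$. By approximation we may take $\psi=(e^{C(T-t)}-1)\omega^2$. For large $C$ we have $\partial_t\psi+a\Delta\psi<0$, so $w_+=0$.
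\end{proof}

\section{Variance estimates for SPDEs with conservative noise}

We now identify the integrand in the martingale representation of a linear observable. Given a solution $\rho$ of \eqref{spde}, the \emph{linearized equation} is \eqref{lin} with $(a,b)=(\Phi'(\rho),\sigma'(\rho))$. We write $J_{s,t}\psi$ for its unforced solution at time $t$, started from $\psi$ at time $s$.

\begin{prop}\label{prop:rep}
Let $\rho$ be a solution on $[t_0,t]$ and let $\varphi\in C_c^\infty(D)$. There is a predictable process $h$ such that
\begin{equation}\label{rep}
\ip{\rho_t}\varphi=\E\big(\ip{\rho_t}\varphi\,\big|\,\cF_{t_0}\big)+\int_{t_0}^t\ip{\sigma(\rho_s)\nabla h_s}{\dd W^\delta_s}.
\end{equation}
For almost every $s$ and all $\psi\in H^{-1}_\omega$,
\begin{equation}\label{hdef}
\ip{h_s}\psi=\E\big(\ip{J_{s,t}\psi}\varphi\,\big|\,\cF_s\big).
\end{equation}
Moreover,
\begin{equation}\label{hbound}
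\E\int_{t_0}^t\|h_s/\omega\|_2^2\dd s\le C_{t-t_0,\varphi},\qquad\E\|\nabla h_s\|^2\le e^{-\lambda\lambda_1(t-s)}\|\nabla\varphi\|^2 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Construction of $h$.} Let $w^r$ solve the linearized equation with forcing $r$, with $g=G=0$ and with $w^r_{t_0}=0$. By \eqref{stab}, the functional $r\mapsto\E\ip{w^r_t}\varphi$ is bounded on the predictable elements of $L^2(\Omega\times(t_0,t);H^{-2}_\omega)$. There is therefore a predictable $h$ which satisfies the first bound in \eqref{hbound} and
\begin{equation}\label{riesz}
\E\ip{w^r_t}\varphi=\E\int_{t_0}^t\ip{r_s}{h_s}\dd s .
\end{equation}

Let $r=\psi\mathbf 1_{(s_1,s_2)}$, where $\psi\in L^2(\Omega;L^2_\omega)$ is $\cF_{s_1}$-measurable. Then Duhamel's formula $w^r_t=\int_{s_1}^{s_2}J_{s,t}\psi\dd s$ holds. To see this, let $R=\psi\mathbf 1_{[s,\infty)}$. The process $J_{s,\cdot}\psi-R$, extended by zero before time $s$, solves \eqref{lin} with forcing $\Delta(aR)$ and $g=bR$. The same is true of $w^r-R$ when $R$ is the primitive of $r$. By \eqref{stab} the solution depends linearly and continuously on $R\in L^2(\Omega\times(t_0,t);L^2_\omega)$, so we may integrate in $s$.

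Insert Duhamel's formula in \eqref{riesz} and differentiate in $s_2$. Letting $s_1$ and $\psi$ range over countable dense sets, and using $\cF_s=\cF_{s-}$, we find that for almost every $s$
\[
\E\ip{h_s}\psi=\E\ip{J_{s,t}\psi}\varphi\qquad\text{for all $\cF_s$-measurable }\psi\in L^2(\Omega;H^{-1}_\omega).
\]
Since $J_{s,t}$ commutes with multiplication by indicators of events in $\cF_s$, this gives \eqref{hdef}. The choice $\psi=-\Delta h_s$, for which $|\psi|_{-1}=\|\nabla h_s\|$, and \eqref{contr} give the second bound in \eqref{hbound}.

\emph{The representation.} Let $(v^k)$ be a bounded predictable process in $\ell^2$. Put $M=\sum_k\int_{t_0}^tv^k\dd B^k$ and $f=\sum_kv^kf_k$, which is a bounded vector field. Let $\rho^\theta$ solve \eqref{spde} with the additional drift $-\theta\nabla\cdot(\sigma(\rho^\theta)f)$ and with $\rho^\theta_{t_0}=\rho_{t_0}$. This drift is of lower order, so the proof of Theorem \ref{thm:stab} applies. By Girsanov's theorem and uniqueness in law,
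\begin{equation}\label{girs}
\E\big(\ip{\rho^\theta_t}\varphi\,e^{-\theta M-\theta^2\langle M\rangle/2}\big)=\E\ip{\rho_t}\varphi .
\end{equation}
The quotient $w^\theta=(\rho^\theta-\rho)/\theta$ solves \eqref{lin} with coefficients $(a^\theta,b^\theta)$ as in \eqref{quot} and with forcing $-\nabla\cdot(\sigma(\rho^\theta)f)$. By \eqref{stab} it is bounded. Hence $\rho^\theta\to\rho$ as $\theta\to0$, and $(a^\theta,b^\theta)\to(a,b)=(\Phi'(\rho),\sigma'(\rho))$ locally in measure. Let $w=w^r$ with $r=-\nabla\cdot(\sigma(\rho)f)$. Then $w^\theta-w$ solves \eqref{lin} with coefficients $(a^\theta,b^\theta)$, drift forcing
\[
\Delta((a^\theta-a)w)-\nabla\cdot((\sigma(\rho^\theta)-\sigma(\rho))f)
\]
and $g=(b^\theta-b)w$. It tends to zero by \eqref{stab} and dominated convergence. Differentiating \eqref{girs} at $\theta=0$ and using \eqref{riesz}, we obtain
\[
\E\big(\ip{\rho_t}\varphi M\big)=\E\ip{w_t}\varphi=\E\int_{t_0}^t\sum_kv^k_s\ip{\sigma(\rho_s)\nabla h_s}{f_k}\dd s .
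\]
Since $(v^k)$ is arbitrary, this identifies the integrand in It\^o's representation theorem.
\end{proof}

If $\rho_{t_0}$ is deterministic, then \eqref{qv}, \eqref{rep} and \eqref{hbound} give
\begin{equation}\label{var}
{\rm Var}\ip{\rho_t}\varphi\le\Lambda^2\delta^d(t-t_0)\|\nabla\varphi\|^2 .
\end{equation}

\section{Existence of stationary solutions in infinite volume}

In this section $D=\R^d$ and $\delta=1$. We construct the solutions $U^m$ and differentiate them with respect to $m$.

A random field or distribution $w$ is \emph{covariant} if $w\circ\tau_{0,x}=w(\cdot+x)$ for all $x$. A covariant process is \emph{stationary} if also $w_t\circ\tau_{s,0}=w_{t+s}$. By uniqueness, solutions with constant initial data are covariant. A covariant field in $L^2(\Omega;L^2_\omega)$ has the form $w(x)=X\circ\tau_{0,x}$ with $X\in L^2(\Omega)$. We identify $w$ with $X$, and write $\E w$ and $\E w^2$ for its moments. The shifts are strongly continuous on $L^2(\Omega)$, and the spatial shifts are ergodic.

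A centred covariant $w\in L^2(\Omega;H^{-1}_\omega)$ has a spectral measure $S_w$, defined by $\E\ip w\varphi^2=\int|\hat\varphi|^2\dd S_w$, where $\hat\varphi(\zeta)=\int e^{-i\zeta\cdot x}\varphi$. Its total mass is $\E w^2\in[0,\infty]$, and $S_w(\{0\})=0$ by ergodicity. For $\kappa\ge0$ let
\[
N_\kappa(w)=\int\frac{S_w(\mathrm d\zeta)}{\kappa+|\zeta|^2}.
\]

\subsection{Construction and rate of relaxation}

\begin{lemma}\label{lem:vol}
Let $w$ solve \eqref{lin} with $r=\Delta F$ and $G=0$. Assume that $w,a,b,F,g$ are covariant, that $\E w=0$, and that $\E(F^2+g^2)$ is locally integrable in time.
\begin{enumerate}
\item[(a)] If $F=g=0$, then $N_0(w_t)+\lambda\int_s^t\E w^2\le N_0(w_s)$ for $s\le t$.
\item[(b)] If $w,a,b,F,g$ are stationary, then $\E w^2\le C\,\E(F^2+g^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=aw+F$ and $B=bw+g$. For $\kappa,\eta>0$ let $K$ be the Schwartz function with $\hat K=(\kappa+|\zeta|^2)^{-1/2}e^{-\eta|\zeta|^2}$. By It\^o's formula,
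\[
\frac{\mathrm d}{\mathrm dt}\E\ip wK^2=2\E\ip wK\ip A{\Delta K}+\iint\nabla K(x)\cdot\nabla K(y)\,Q(x-y)\,\E\big(B(x)B(y)\big)\dd x\dd y .
\]
The function $Q(x)\E(B(x)B(0))$ is positive definite, so it is the Fourier transform of a positive measure of mass $F_1\E B^2$. Since $|\zeta||\hat K|\le1$, the last term is at most $F_1\E B^2$. As $\eta\to0$, the first term converges to
\[
-2\E(wA)+2\E\big(A\,\kappa(\kappa-\Delta)^{-1}w\big),
\]
and it is dominated by $\E w^2+\E A^2$. Moreover $\E(\kappa(\kappa-\Delta)^{-1}w)^2\le\kappa N_\kappa(w)\le\E w^2$. Admissibility and Young's inequality therefore give
\[
N_\kappa(w_t)+\lambda\int_s^t\E w^2\le N_\kappa(w_s)+C\int_s^t\big(\kappa N_\kappa(w)+\E F^2+\E g^2\big).
\]
For (a), apply Gr\"onwall's inequality and let $\kappa\to0$. In case (b), $N_\kappa(w_t)=N_\kappa(w_s)<\infty$, and $\kappa N_\kappa(w)\to S_w(\{0\})=0$.
\end{proof}

\begin{theorem}\label{thm:U}
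For every $m\in\R$ there is a unique stationary solution $U^m$ of \eqref{spde} on $\R\times\R^d$ with $\E U^m=m$. It satisfies
\begin{equation}\label{Ulip}
\E(U^m-m)^2\le C,\qquad\E(U^m-U^{m'})^2\le C|m-m'|^2,\qquad U^m\le U^{m'}\ \text{ if }m\le m' .
\end{equation}
If $\rho^s$ denotes the solution started from the constant $m$ at time $s$, then for all $T>0$
\begin{equation}\label{rate}
\frac1T\int_T^{2T}\E(\rho^0_t-U^m_t)^2\dd t\le CT^{-d/2}.
\end{equation}
The constants do not depend on $m$.
\end{theorem}

\begin{proof}
\emph{Two starting times.} Let $0\le s\le3T$ and $w=\rho^{-s}-\rho^0$. By covariance, $\E\Phi(\rho^{-s})$ and $\E\Phi(\rho^0)$ are constant in space, so both solutions have mean $m$. By \eqref{var}, $\E\ip{w_t}\varphi^2\le CT\|\nabla\varphi\|^2$ for $0\le t\le4T$ and all test functions. This means that $S_{w_t}(\mathrm d\zeta)\le CT|\zeta|^2\dd\zeta$. Splitting the integral that defines $N(t)=N_0(w_t)$ at $|\zeta|=R$ gives
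\[
N(t)\le CTR^d+R^{-2}\,\E w_t^2\qquad\text{for all }R>0 .
\]
In particular $N(t)$ is finite for almost every $t$. Choosing $R$ with $CTR^d=N(t)/2$, we get $\E w_t^2\ge cT^{-2/d}N(t)^{1+2/d}$. By Lemma \ref{lem:vol}(a), $N$ is nonincreasing and $N'\le-cT^{-2/d}N^{1+2/d}$ almost everywhere. Hence $N^{-2/d}$ grows at rate at least $cT^{-2/d}$, and $N(T)\le CT^{1-d/2}$. Using Lemma \ref{lem:vol}(a) once more,
\begin{equation}\label{two}
\int_T^{4T}\E(\rho^{-s}_t-\rho^0_t)^2\dd t\le CT^{1-d/2}.
\end{equation}

\emph{The pullback limit.} Let $X_t=\rho_0^{-t}$, which belongs to $L^2(\Omega)$ for almost every $t>0$. By a shift in time, the integrand in \eqref{two} equals $\E(X_{t+s}-X_t)^2$. Thus
\[
\frac1{T^2}\int_T^{4T}\!\!\int_T^{4T}\E(X_t-X_{t'})^2\dd t\dd t'\le CT^{-d/2}.
\]
The averages $\bar X_T=\frac1T\int_T^{2T}X_t\dd t$ therefore satisfy $\|\bar X_T-\bar X_{T'}\|_{L^2(\Omega)}\le CT^{-d/4}$ for $T\le T'\le2T$. Summing over dyadic scales, they converge to an $\cF_0$-measurable $X_\infty$ with mean $m$, and
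\[
\frac1T\int_T^{2T}\E(X_t-X_\infty)^2\dd t\le CT^{-d/2}.
\]
This is \eqref{rate} for the stationary process $U^m(t,x)=X_\infty\circ\tau_{t,x}$.

Choose $t_n\to\infty$ such that both $\E(X_{t_n}-X_\infty)^2$ and $\int_{t_n}^{t_n+1}\E(X_t-X_\infty)^2\dd t$ tend to zero. By the second property, $\rho^{-t_n}\to U^m$ in $L^2(\Omega\times(0,1);L^2_\omega)$. By the first property and \eqref{stab}, $\rho^{-t_n}$ converges to the solution started from $U^m_0$. Both limits are continuous in time with values in $L^2(\Omega;H^{-1}_\omega)$. So $U^m$ has a modification which is a solution on $[0,1]$, and by stationarity on $\R$.

\emph{Properties.} Let $U,U'$ be stationary solutions with means $m,m'$, and let $(a,b)$ be as in \eqref{quot}. Lemma \ref{lem:vol}(b) applies to $w=U-U'-(m-m')$, with $F=a(m-m')$ and $g=b(m-m')$. This gives uniqueness and the second bound in \eqref{Ulip}. The lemma also applies to $w=U^m-m$, with $F=0$ and $g=\sigma(m)$, which gives the first bound. The ordering is inherited from the solutions with constant data, by Lemma \ref{lem:kato}.
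\end{proof}

\subsection{Linear response}

\begin{prop}\label{prop:V}
The map $m\mapsto U^m\in L^2(\Omega)$ is $C^1$. Its derivative $V^m$ is a stationary solution of the unforced equation linearized at $U^m$, with $V^m\ge0$, $\E V^m=1$ and $\E(V^m)^2\le C$. The function $\bP$ in \eqref{eff} is $C^1$, with
\[
\bP'(m)=\E\big(\Phi'(U^m)V^m\big)\in[\lambda,\Lambda].
\]
The function $\chi$ is bounded and Lipschitz, and $\chi(m)=0$ if and only if $\sigma(m)=0$.
\end{prop}

\begin{proof}
Let $m_n\to m$ and $V_n=(U^{m_n}-U^m)/(m_n-m)$. These fields are nonnegative, have mean one and are bounded in $L^2(\Omega)$. They solve unforced equations whose coefficients $(a_n,b_n)$ converge boundedly in probability to $(a,b)=(\Phi'(U^m),\sigma'(U^m))$. Along a subsequence $V_n\rightharpoonup V$, and then $a_nV_n\rightharpoonup aV$ and $b_nV_n\rightharpoonup bV$. Stochastic integration is weakly continuous, so $V$ is a stationary solution of the linearized equation with mean one. By Lemma \ref{lem:vol}(b) there is only one such solution, and
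\[
\E(V_n-V)^2\le C\,\E\big((|a_n-a|^2+|b_n-b|^2)V^2\big)\to0 .
\]
This proves differentiability. The same inequality with $V^{m_n}$ in place of $V_n$ and $(a_n,b_n)=(\Phi',\sigma')(U^{m_n})$ proves that the derivative is continuous. The claims on $\bP$ follow from $\Phi(U^{m_n})-\Phi(U^m)=(m_n-m)a_nV_n$. The function $\chi$ is bounded and Lipschitz by \eqref{Ulip}.

If $\sigma(m)=0$, then $U^m=m$ and $\chi(m)=0$. By \eqref{Ulip}, $U^m$ therefore never crosses a zero of $\sigma$, so that $\sigma(U^m)$ has a fixed sign. Since $\chi(m)\ge(\E\sigma(U^m))^2$, the equality $\chi(m)=0$ forces $\sigma(U^m)=0$. Then $U^m-m$ solves an unforced equation with $b=0$. Lemma \ref{lem:vol}(b) gives $U^m=m$, and so $\sigma(m)=0$.
\end{proof}

\begin{remark}
If $\sigma(m)\ne0$, the constant $m$ is not a solution, so $U^m$ is random. If in addition $\Phi$ is strictly convex and $\sigma(0)=0$, then $\bP(m)>\Phi(m)$ while $\bP(0)=\Phi(0)$. The diffusivity is thus changed by the noise, even in the It\^o form of the equation.
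\end{remark}

\section{Local equilibrium and ergodicity}

We now compare arbitrary solutions with the stationary ones, and draw the consequences for invariant measures.

For a stationary field $Z$, let $Z^\delta(t,x)$ be $Z(t/\delta^2,x/\delta)$ evaluated at the white noise $\delta^{1+d/2}\xi(\delta^2\cdot,\delta\,\cdot)$. Then $U^{m,\delta}$ solves \eqref{spde} on $\R^d$ with the noise $W^\delta$. For a deterministic function $u$ we write $U^{u,\delta}$ for the field $(t,x)\mapsto U^{u(t,x),\delta}(t,x)$, which is a measurable function with values in $L^2(\Omega)$. We use the same notation for other families of stationary fields. The norm of $L^2(\Omega\times(0,T);L^2_\omega)$ is denoted by $\|\cdot\|_*$.

We will use two elementary facts. First, by the mean ergodic theorem,
\begin{equation}\label{erg}
\ip{Z_t^\delta-\E Z}\psi\to0\quad\text{in }L^2(\Omega)\text{, for every }\psi\in L^1(\R^d).
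\end{equation}
The second follows by approximating with operators of finite rank.
\begin{enumerate}
\item[(C)] Let $E$ be a Hilbert space and let $Y_\delta$ be bounded in $L^2(X;E)$ for a measure space $X$. If $l(Y_\delta)\to0$ in $L^2(X)$ for each $l\in E^*$, then $\mathcal KY_\delta\to0$ in $L^2(X;E')$ for each compact operator $\mathcal K:E\to E'$.
\end{enumerate}

\subsection{The hydrodynamic limit and its linearization}

\begin{lemma}[Gluing]\label{lem:glue}
For $p\in\R^n$ let $Z^p,A^p,B^p$ be adapted stationary fields with
\[
\dd Z^p=\Delta A^p\dd t-\nabla\cdot(B^p\dd W^1).
\]
Assume that, as elements of $L^2(\Omega)$, they are continuous in $p$ and grow at most linearly. Put $\tilde Z^p=Z^p-\E Z^p$ and $\tilde A^p=A^p-\E A^p$. Let $p\in L^2(0,T;L^2_\omega)^n$ be deterministic and let $\eta>0$. Then for small $\delta$ there are adapted processes on $[0,T]\times D$ with $z_0=0$,
\begin{gather*}
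\dd z=(\Delta\alpha+r)\dd t-\nabla\cdot(\beta\dd W^\delta)+G\cdot\dd W^\delta,\\
\|z-\tilde Z^{p,\delta}\|_*+\|\alpha-\tilde A^{p,\delta}\|_*+\|\beta-B^{p,\delta}\|_*\le\eta,
\end{gather*}
such that, as $\delta\to0$, $\|G\|_*$ stays bounded and $\sup_t\E\|z_t\|^2_{-1,\omega}+\E\int_0^T\|r\|^2_{-2,\omega}\to0$.
\end{lemma}

\begin{proof}
Take finitely many disjoint open boxes $C_j$, compactly contained in $(0,T)\times D$, or in $(0,T)\times(0,1)^d$ on the torus. Take also $p_j\in\R^n$ and $\psi_j\in C_c^\infty(C_j;[0,1])$, and set
\[
(z,\alpha,\beta)=\sum_j\psi_j\,(\tilde Z^{p_j,\delta},\tilde A^{p_j,\delta},B^{p_j,\delta}).
\]
By stationarity, the three norms in the statement do not depend on $\delta$. The measure $\omega^2\dd x\dd t$ is finite. By continuity, linear growth and Vitali's theorem, the norms tend to zero as $\sum p_j\mathbf 1_{C_j}\to p$ and $\sum\psi_j\to1$ in $L^2(0,T;L^2_\omega)$. We fix a choice for which their sum is at most $\eta$. The product rule gives the equation, with
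\[
r=\sum_j\Big(\tilde Z^{p_j,\delta}\partial_t\psi_j-2\nabla\cdot(\tilde A^{p_j,\delta}\nabla\psi_j)+\tilde A^{p_j,\delta}\Delta\psi_j\Big),\qquad G=\sum_jB^{p_j,\delta}\nabla\psi_j .
\]
The norm of $G$ does not depend on $\delta$. For $\psi\in C_c^\infty(D)$, the maps $Z\mapsto\psi Z\in H^{-1}_\omega$ and $A\mapsto\nabla\cdot(A\nabla\psi)\in H^{-2}_\omega$ are compact on $L^2(\operatorname{supp}\psi)$. The limits therefore follow from \eqref{erg} and (C). They are uniform in $t$, because the fields are stationary and the $\psi_j$ are smooth.
\end{proof}

Theorem \ref{thm:stab}, applied with $(\bP,0)$ in place of $(\Phi,\sigma)$, shows that
\begin{equation}\label{limit}
\partial_tu=\Delta(\bP(u)-\Psi)
\end{equation}
is well posed in $H^{-1}_\omega$. So is $\partial_t\bar w=\Delta(\bP'(u)\bar w)$, whose solution operator we denote by $\bar J_{s,t}$.

\begin{theorem}\label{thm:hydro}
Let $\rho^\delta$ solve \eqref{spde} on $[0,T]$, and assume that $\rho^\delta_0\to u_0$ in $L^2(\Omega;H^{-1}_\omega)$ for a deterministic $u_0$. Let $u$ solve \eqref{limit} with initial datum $u_0$. Then, as $\delta\to0$:
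\begin{enumerate}
\item[(a)] $\sup_{t\le T}\E\|\rho^\delta_t-u_t\|^2_{-1,\omega}\to0$ and $\|\rho^\delta-U^{u,\delta}\|_*\to0$.
\item[(b)] The flow linearized at $\rho^\delta$ satisfies $J^\delta_{s,t}\psi\to\bar J_{s,t}\psi$ in $L^2(\Omega;H^{-1}_\omega)$, for all $0\le s\le t\le T$ and $\psi\in H^{-1}_\omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Apply Lemma \ref{lem:glue} to the family $(U^m,\Phi(U^m),\sigma(U^m))$ and to $p=u$. Put $v=u+z$. In the norm $\|\cdot\|_*$, the fields $v$, $\bP(u)+\alpha$ and $\beta$ are within $\eta$ of $U^{u,\delta}$, $\Phi(U^{u,\delta})$ and $\sigma(U^{u,\delta})$, respectively. Hence
\[
F=\Phi(v)-\bP(u)-\alpha\qquad\text{and}\qquad g=\sigma(v)-\beta
\]
have norm at most $C\eta$. The difference $w=\rho^\delta-v$ solves \eqref{lin} with coefficients as in \eqref{quot} and with the forcing $(\Delta F-r,\,g,\,-G)$. Since $\eta_\delta\to0$, estimate \eqref{stab} gives
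\[
\limsup_{\delta\to0}\Big(\sup_t\E\|w_t\|_{-1,\omega}^2+\|w\|_*^2\Big)\le C_T\eta^2 .
\]
As $\eta$ is arbitrary and $\sup_t\E\|z_t\|_{-1,\omega}^2\to0$, both claims follow.

(b) By (a) we may restart at time $s$, so let $s=0$ and $\bar w=\bar J_{0,\cdot}\psi$. By Proposition \ref{prop:V}, Lemma \ref{lem:glue} applies to the family
\[
\big(yV^m,\ y\Phi'(U^m)V^m,\ y\sigma'(U^m)V^m\big),\qquad(m,y)\in\R^2,
\]
and to $p=(u,\bar w)$. The first two components have the means $y$ and $y\bP'(m)$. Put $v=\bar w+z$. Then $J^\delta_{0,\cdot}\psi-v$ starts from zero and solves the linearized equation with the forcing $(\Delta F-r,g,-G)$, where now
\[
F=\Phi'(\rho^\delta)v-\bP'(u)\bar w-\alpha,\qquad g=\sigma'(\rho^\delta)v-\beta .
\]
Up to errors of norm $C\eta$, these fields equal
\begin{equation}\label{err}
\big(\Phi'(\rho^\delta)-\Phi'(U^{u,\delta})\big)\,\bar wV^{u,\delta}\qquad\text{and}\qquad\big(\sigma'(\rho^\delta)-\sigma'(U^{u,\delta})\big)\,\bar wV^{u,\delta}.
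\end{equation}
Under the finite measure $\omega^2\dd x\dd t\dd\PP$, the distribution of $(U^{u,\delta},\bar wV^{u,\delta})$ does not depend on $\delta$. Hence $U^{u,\delta}$ is tight and $|\bar wV^{u,\delta}|^2$ is uniformly integrable. By (a) and the continuity of $\Phi'$ and $\sigma'$, the bounded differences in \eqref{err} tend to zero in measure. So both fields in \eqref{err} tend to zero in $\|\cdot\|_*$, and we conclude with \eqref{stab} as before.
\end{proof}

Part (a) gives local equilibrium on average over the domain. The Kato inequality makes it uniform in space.

\begin{cor}\label{cor:point}
In the setting of Theorem \ref{thm:hydro}, let $0<t_1<t_2<T$ and let $K\subset D$ be compact, with $K\subset(0,1)^d$ on the torus. Then
\[
\lim_{\delta\to0}\ \esup_{x\in K}\int_{t_1}^{t_2}\E\big|\rho^\delta(t,x)-U^{u,\delta}(t,x)\big|\dd t=0 .
\]
\end{cor}

\begin{proof}
By Lemma \ref{lem:reg}, $u$ is continuous in $(0,T)\times D$. Write $\cQ_r(t,x)=(t-r^2,t+r^2)\times B_r(x)$. For small $r$, cover $[t_1,t_2]$ by at most $Cr^{-2}$ intervals $(s_i-r^2,s_i+r^2)$, and $K$ by finitely many balls $B_r(x_j)$, with centres in these sets. Let $o_r$ be the largest oscillation of $u$ on a cylinder $\cQ_{2r}(s_i,x_j)$, so that $o_r\to0$ as $r\to0$.

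Fix $i,j$ and let $m=u(s_i,x_j)$. The difference $w=\rho^\delta-U^{m,\delta}$ solves an unforced equation near $\cQ_{2r}(s_i,x_j)$. Lemma \ref{lem:kato}, applied to $\pm w$ from almost any initial time, gives $\partial_t\E|w|\le\Delta\E(a|w|)$ there. By Lemma \ref{lem:mean}, Theorem \ref{thm:hydro}(a) and \eqref{Ulip},
\[
\limsup_{\delta\to0}\ \esup_{B_r(x_j)}\int_{s_i-r^2}^{s_i+r^2}\E|w|\dd t\le Cr^{-d}\limsup_{\delta\to0}\int_{\cQ_{2r}(s_i,x_j)}\E|w|\le Cr^2o_r .
\]
Also $\E|U^{m,\delta}-U^{u,\delta}|\le Co_r$ on the cylinder. Summing over $i$ bounds the limit superior in the statement by $Co_r$.
\end{proof}

\subsection{The invariant measures on the whole space}

Let $D=\R^d$ and $\delta=1$. Let $P_t$ be the Markov semigroup of \eqref{spde} on $H^{-1}_\omega\supset\cX$, and let $\mu_m$ be the law of $U^m_0$.

\begin{theorem}\label{thm:class}
\begin{enumerate}
\item[(a)] Let $\rho$ and $u$ solve \eqref{spde} and \eqref{limit} with the same initial datum $\rho_0\in\cX$. Then, for every $L>0$,
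\[
\lim_{T\to\infty}\frac1T\int_T^{2T}\E\int_{B_L}\big|\rho(t,x)-U^{u(t,0)}(t,x)\big|\dd x\dd t=0 .
\]
If $\rho_0(R\,\cdot)$ converges to a constant $m$ in the sense of distributions as $R\to\infty$, then $u(t,0)$ may be replaced by $m$.
\item[(b)] A probability measure $\mu$ is invariant and satisfies $\mu(\cX)=1$ if and only if $\mu=\int\mu_m\,\pi(\mathrm dm)$ for a probability measure $\pi$ on $\R$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Put $\delta=T^{-1/2}$ and rescale diffusively. The rescaled data $\rho_0^\delta=\rho_0(\cdot/\delta)$ satisfy $\sup_{\delta\le1}\int\omega|\rho_0^\delta|^2<\infty$, as one sees by summing over dyadic annuli. Multiplication by $\omega^{1/2}$ is compact from $L^2$ to $H^{-1}$. Every sequence $T\to\infty$ therefore has a subsequence along which $\rho^\delta_0$ converges in $H^{-1}_\omega$ to some $v_0$. It suffices to prove the claim along such a subsequence.

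Let $v$ solve \eqref{limit} with datum $v_0$. Corollary \ref{cor:point} on $[1,2]\times\bar B_1$, written in the original variables, says that
\[
\esup_{|x|\le\sqrt T}\ \frac1T\int_T^{2T}\E\big|\rho(t,x)-U^{v(t/T,\,x/\sqrt T)}(t,x)\big|\dd t\to0 .
\]
Equation \eqref{limit} is invariant under the scaling. By \eqref{stab} and Lemma \ref{lem:reg}, $u(T\,\cdot,\sqrt T\,\cdot)\to v$ locally uniformly in $(0,\infty)\times\R^d$. Hence $v(t/T,x/\sqrt T)-u(t,0)\to0$ uniformly on $[T,2T]\times B_L$, and \eqref{Ulip} gives the claim. Under the additional hypothesis $v_0=m$, so that $v=m$.

(b) Each $\mu_m$ is invariant, and $\mu_m(\cX)=1$ by the pointwise ergodic theorem. Conversely, let $\mu$ be invariant with $\mu(\cX)=1$. Let $\pi_T$ be the law of $u(t,0)$ when $\rho_0$ has law $\mu$ and $t$ is independent and uniform on $[T,2T]$. This is well defined, since $u(t,0)$ is continuous in $(t,\rho_0)$. Let $H$ be a bounded Lipschitz function of finitely many observables $\ip\rho{\varphi_i}$ with $\varphi_i\in C_c^\infty(\R^d)$. Invariance, part (a) and dominated convergence give
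\begin{equation}\label{mix}
\mu(H)=\int\frac1T\int_T^{2T}P_tH\dd t\dd\mu=\int\mu_m(H)\,\pi_T(\mathrm dm)+o(1).
\end{equation}
Take $H_R=\min\{1,|\ip\rho q|/R\}$. By \eqref{Ulip}, $\mu_m(H_R)\ge1/2$ if $R$ is large and $|m|\ge2R$. So $\limsup_T\pi_T(|m|\ge2R)\le2\mu(H_R)$, which tends to zero as $R\to\infty$. Hence $\pi_T$ converges weakly to a probability measure $\pi$ along a sequence. Since $m\mapsto\mu_m(H)$ is bounded and continuous, \eqref{mix} gives $\mu(H)=\int\mu_m(H)\,\pi(\mathrm dm)$. Such functions $H$ determine the measure.
\end{proof}

\subsection{Steady states and Fourier's law}

If $D$ is a bounded domain, let $u_*=\bP^{-1}(\Psi)$. If $D=\T^d$, let $u_*$ be a constant, and consider only data with that mean.

\begin{theorem}\label{thm:ness}
For each $\delta$, equation \eqref{spde} has a unique invariant probability measure on $H^{-1}$. It is the law at time zero of a solution $\rho^{*,\delta}$ on $\R$ with $\rho_t^{*,\delta}=\rho_0^{*,\delta}\circ\tau_{t,0}$. As $\delta\to0$, for $K$ as in Corollary \ref{cor:point},
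\[
\E\|\rho_0^{*,\delta}-u_*\|_{-1}^2\to0,\qquad\E\|\rho_0^{*,\delta}-U_0^{u_*,\delta}\|^2\to0,\qquad\esup_K\,\E|\rho_0^{*,\delta}-U_0^{u_*,\delta}|\to0 .
\]
On a bounded domain the mean current is $-\nabla\E\Phi(\rho^{*,\delta})=-\bP'(u_*)\nabla u_*$.
\end{theorem}

\begin{proof}
Let $\rho^s$ be the solution started from $u_*$ at time $s$, and let $e_\delta^2=\sup_{t\le1}\E|\rho^0_t-u_*|_{-1}^2$. On differences of admitted data, $|\cdot|_{-1}$ and $\|\cdot\|_{-1}$ are equivalent. Since $u_*$ is a time-independent solution of \eqref{limit}, Theorem \ref{thm:hydro}(a) gives $e_\delta\to0$. By \eqref{contr},
\[
\E|\rho^{s'}_t-\rho^s_t|_{-1}^2\le e^{-\lambda\lambda_1(t-s)}e_\delta^2\qquad\text{for }s-1\le s'\le s\le t .
\]
So $\rho^s_t$ converges as $s\to-\infty$ to a limit $\rho^{*,\delta}_t$, and $\E|\rho_t^{*,\delta}-u_*|_{-1}^2\le Ce_\delta^2$. The limit commutes with time shifts, and it is a solution by \eqref{stab}. By \eqref{contr} it attracts every solution with deterministic data, so its law is the only invariant measure.

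Theorem \ref{thm:hydro}(a) and Corollary \ref{cor:point} now apply to $\rho^{*,\delta}$, with $u=u_*$. The law of $(\rho_t^{*,\delta},U_t^{u_*,\delta})$ does not depend on $t$, so the time integrals there can be dropped. Finally, taking expectations in \eqref{spde} gives $\Delta(\E\Phi(\rho^{*,\delta})-\Psi)=0$ in $H^{-2}$. The Dirichlet Laplacian is injective, so $\E\Phi(\rho^{*,\delta})=\Psi=\bP(u_*)$.
\end{proof}

\section{Gaussian fluctuations}

\subsection{The central limit theorem}

We treat three situations together:
\begin{enumerate}
\item[(I)] $t_0=0$, and $\rho^\delta$ and $u$ are as in Theorem \ref{thm:hydro}, with deterministic $\rho^\delta_0$.
\item[(II)] $t_0=-\infty$, $D$ is the torus or a bounded domain, $\rho^\delta=\rho^{*,\delta}$ and $u=u_*$.
\item[(III)] $t_0=-\infty$, $D=\R^d$, $\rho^\delta=U^{m,\delta}$ and $u=m$.
\end{enumerate}
For $t>t_0$ and $\varphi\in C_c^\infty(D)$ let
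\[
Y^\delta_t(\varphi)=\delta^{-d/2}\ip{\rho^\delta_t-\E\rho^\delta_t}\varphi,\qquad\bar h^{t,\varphi}_s=\bar J_{s,t}^*\varphi .
\]
Thus $\bar h^{t,\varphi}$ solves the backward equation $\partial_s\bar h+\bP'(u)\Delta\bar h=0$ with $\bar h_t=\varphi$.

\begin{theorem}\label{thm:clt}
Let $d\ge1$. In each of the cases (I)--(III), the variables $Y^\delta_t(\varphi)$ converge jointly in law, together with their covariances, to a centred Gaussian family with
\begin{equation}\label{cov}
\E\,Y_t(\varphi)Y_{t'}(\varphi')=\int_{t_0}^{t\wedge t'}\!\!\int_D\chi(u_s)\,\nabla\bar h_s^{t,\varphi}\cdot\nabla\bar h_s^{t',\varphi'}\dd x\dd s .
\end{equation}
This is the law of the mild solution of \eqref{OU} started from zero at time $t_0$.
\end{theorem}

\begin{proof}
Let $S=0$ in case (I), and let $S$ be large otherwise. Then $\rho^\delta_{-S}\to u_{-S}$ in $L^2(\Omega;H^{-1}_\omega)$. In case (II) this is Theorem \ref{thm:ness}. In case (III) it follows from \eqref{erg} and (C), applied to $\omega^{1/2}(U^{m,\delta}_{-S}-m)$ and to multiplication by $\omega^{1/2}$. So Theorem \ref{thm:hydro} applies from time $-S$ on. By Proposition \ref{prop:rep},
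\begin{equation}\label{split}
Y^\delta_t(\varphi)=\E\big(Y_t^\delta(\varphi)\,\big|\,\cF_{-S}\big)+\delta^{-d/2}\int_{-S}^t\ip{\sigma(\rho^\delta_s)\nabla h^\delta_s}{\dd W^\delta_s}.
\end{equation}

\emph{The integrand.} By \eqref{hdef} and Theorem \ref{thm:hydro}(b), $\ip{h^\delta_s}\psi\to\ip{\bar h_s^{t,\varphi}}\psi$ in $L^2(\Omega)$ for every $\psi\in H^{-1}_\omega$. By \eqref{stab} and dominated convergence, this holds in $L^2(\Omega\times(-S,t))$ as well. By \eqref{hbound}, $h^\delta/\omega$ is bounded in $L^2(\Omega\times(-S,t);H^2)$, and its weak limit $\bar h^{t,\varphi}/\omega$ lies in the same space. Multiplication by $\omega$ is compact from $H^2$ to $H^1$. So (C) gives
\[
\E\int_{-S}^t\|\nabla h^\delta_s-\nabla\bar h^{t,\varphi}_s\|^2\dd s\to0 .
\]
By \eqref{qv}, replacing $h^\delta$ by $\bar h^{t,\varphi}$ in \eqref{split} causes an error which tends to zero in $L^2(\Omega)$. Up to such an error, a linear combination of the stochastic integrals in \eqref{split} equals
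\[
M^\delta=\delta^{-d/2}\int_I\ip{\sigma(\rho^\delta_s)K_s}{\dd W^\delta_s},\qquad K_s=\sum_ic_i\mathbf 1_{\{s<t_i\}}\nabla\bar h_s^{t_i,\varphi_i},
\]
where $I=(-S,\max t_i)$ and $K\in L^2(I\times D;\R^d)$ is deterministic.

\emph{The quadratic variation.} By \eqref{qv}, the quadratic variation $\langle M^\delta\rangle=\int_I\|q_\delta*(\sigma(\rho^\delta)K)\|_{L^2}^2$ is bounded by the constant $\Lambda^2\int_I\|K\|^2$. We claim that
\begin{equation}\label{qvlim}
\langle M^\delta\rangle\to\Sigma:=\int_I\int_D\chi(u)|K|^2\qquad\text{in probability.}
\end{equation}
Changing $\sigma(\rho^\delta)K$ by $\eta$ in $L^2(\Omega\times I\times D)$ changes $\langle M^\delta\rangle^{1/2}$ by at most $\eta$ in $L^2(\Omega)$. We may therefore make the following reductions, in this order. We take $K$ bounded with compact support. We replace $\rho^\delta$ by $U^{u,\delta}$, using Theorem \ref{thm:hydro}(a). We replace $u$ by a step function $\sum m_j\mathbf 1_{C_j}$ on boxes as in Lemma \ref{lem:glue}, using \eqref{Ulip}. Finally, we take $K$ smooth and compactly supported in $\bigcup C_j$. These steps change $\Sigma$ arbitrarily little, because $\chi$ is bounded and Lipschitz. Now, on $C_j$,
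\[
q_\delta*\big(\sigma(U^{m_j,\delta})K\big)=\big(q*\sigma(U^{m_j})\big)^\delta K+O(\delta),
\]
and \eqref{qvlim} follows from \eqref{erg} for the bounded stationary field $|q*\sigma(U^{m_j})|^2$.

Since $\langle M^\delta\rangle$ is bounded by a constant, $\E\exp(iM^\delta+\frac12\langle M^\delta\rangle)=1$. Together with \eqref{qvlim}, this gives $\E e^{iM^\delta}\to e^{-\Sigma/2}$. Also $\E(M^\delta)^2\to\Sigma$. In case (I) the first term in \eqref{split} vanishes, and the proof is complete.

\emph{The remote past.} In the other cases it remains to show that
\[
R^\delta_S=\E\big|\E(Y^\delta_t(\varphi)\,|\,\cF_{-S})\big|^2
\]
tends to zero as $S\to\infty$, uniformly in $\delta$. This also shows that the integral in \eqref{cov} converges.

In case (II), apply \eqref{rep} from a time $-S'<-S$ and let $S'\to\infty$. The conditional expectation given $\cF_{-S'}$ converges to the mean, by Kolmogorov's zero-one law. So \eqref{qv} and \eqref{hbound} give $R_S^\delta\le Ce^{-\lambda\lambda_1(t+S)}\|\nabla\varphi\|^2$.

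In case (III), a solution started from $m$ at a time $s\in[-S,t]$ has mean $m$ and is independent of $\cF_{-S}$. It can therefore be subtracted from $U^{m,\delta}$, in place of $m$, inside the conditional expectation. After rescaling, and with $\rho^0$ as in Theorem \ref{thm:U}, this gives
\begin{equation}\label{tail}
R_S^\delta\le\delta^{-d}\|\varphi\|_{L^1}^2\ \E(\rho^0_\theta-U^m_\theta)^2\qquad\text{for all }0\le\theta\le(t+S)/\delta^2 .
\end{equation}
Averaging over the upper half of this range and using \eqref{rate}, we get $R^\delta_S\le C\|\varphi\|^2_{L^1}(t+S)^{-d/2}$.
\end{proof}

\begin{remark}
The same proof covers the whole regime $\eps=\theta^2\delta^d$ with $\theta,\delta\to0$, in cases (I) and (II). The limit then has $\bP=\Phi$ and $\chi=\sigma^2$, and the normalization is $\eps^{-1/2}$. Indeed, $\theta\sigma$ satisfies Assumption \ref{ass:coef} with the same constants, and no gluing is needed in Theorem \ref{thm:hydro}. One compares $\rho^\delta$ with $u$, with forcing $g=\theta\sigma(u)$. One compares $J^\delta\psi$ with $\bar w$, with $F=(\Phi'(\rho^\delta)-\Phi'(u))\bar w$ and $g=\theta\sigma'(\rho^\delta)\bar w$.
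\end{remark}

\subsection{Application to the invariant measures}

In infinite volume the limit is white noise, and its variance satisfies the Einstein relation between compressibility, mobility and diffusivity.

\begin{cor}\label{cor:white}
If $\rho$ has law $\mu_m$, then the finite-dimensional distributions of $\delta^{-d/2}(\rho(\cdot/\delta)-m)$ converge to those of white noise with variance $\chi(m)/(2\bP'(m))$. If $\sigma(m)\neq0$, the rate in \eqref{rate} is optimal:
\[
\liminf_{t\to\infty}\ t^{d/2}\,\E(\rho^0_t-U^m_t)^2>0 .
\]
\end{cor}

\begin{proof}
Let $\bar a=\bP'(m)$. In case (III), $\bar h^{0,\varphi}_{-s}=e^{s\bar a\Delta}\varphi$, and $\int_S^\infty\|\nabla e^{s\bar a\Delta}\varphi\|^2\dd s=\|e^{S\bar a\Delta}\varphi\|^2/(2\bar a)$. The choice $S=0$ gives the first claim. The two terms in \eqref{split} are orthogonal, and we have found the limiting variances of their sum and of the second term. With $t=0$ and $S=1$, this gives $R_1^\delta\to\chi(m)\|e^{\bar a\Delta}\varphi\|^2/(2\bar a)$. The limit is positive for $\varphi\ne0$, by Proposition \ref{prop:V}. Now use \eqref{tail} with $\theta=\delta^{-2}$.
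\end{proof}

Between reservoirs the limit is in general not white.

\begin{cor}[Long-range correlations]\label{cor:long}
Let $D$ be bounded and connected, and let $\cC(\varphi,\varphi')=\E\,Y_0(\varphi)Y_0(\varphi')$ be the limiting covariance of the invariant measure. If $\chi\circ\bP^{-1}$ is not affine on $\Psi(D)$, then $\cC(\varphi,\varphi')\ne0$ for some $\varphi,\varphi'\in C_c^\infty(D)$ with disjoint supports.
\end{cor}

\begin{proof}
Write $\bar a=\bP'(u_*)$ and $\chi_*=\chi(u_*)$. The operator $\mathcal L=\bar a\Delta$ is self-adjoint on $L^2(D,\mathrm dx/\bar a)$, and
\[
\cC(\varphi,\varphi')=\int_0^\infty\!\!\int_D\chi_*\nabla e^{s\mathcal L}\varphi\cdot\nabla e^{s\mathcal L}\varphi'\dd x\dd s,\qquad\int_0^\infty\|\nabla e^{s\mathcal L}\varphi\|^2\dd s=\int_D\frac{\varphi^2}{2\bar a}.
\]
So $\cC$ is a bounded form on $L^2(D)$, and $2\cC(\mathcal L\varphi,\varphi)=-\int\chi_*|\nabla\varphi|^2$ for $\varphi\in C_c^\infty(D)$.

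Suppose that $\cC$ vanishes on all pairs with disjoint supports. The associated operator then commutes with the indicator of every box, so it is multiplication by a bounded function $k$. Thus
\[
2\int k\bar a\,\varphi\Delta\varphi=-\int\chi_*|\nabla\varphi|^2 .
\]
Apply this to $\varphi\cos(Nx_1)$ and to $\varphi\sin(Nx_1)$, and add. The terms of order $N^2$ give $2k\bar a=\chi_*$. The remaining terms give $\int\chi_*\Delta(\varphi^2)=0$. By polarization, $\chi_*=f(\Psi)$ is harmonic, where $f=\chi\circ\bP^{-1}$. By hypothesis $\Psi$ is not constant. Near a point where $\nabla\Psi\neq0$, the function $f$ is then smooth and $f''(\Psi)|\nabla\Psi|^2=0$. Hence $f(\Psi)=c_1\Psi+c_2$ near that point. Both sides are harmonic, so they agree on all of $D$, which contradicts the hypothesis.
\end{proof}

\appendix

\section{Regularity for the limit equation}

\begin{lemma}\label{lem:reg}
Let $u\in L^2(\mathcal O)$ solve $\partial_tu=\Delta\bP(u)$ in the sense of distributions in an open set $\mathcal O\subset\R^{1+d}$. On each compact subset of $\mathcal O$, $u$ is H\"older continuous, with norm at most $C\|u\|_{L^2(\mathcal O)}$.
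\end{lemma}

\begin{proof}
A spatial difference quotient $w$ of $u$ solves $\partial_tw=\Delta(aw)$ with $\lambda\le a\le\Lambda$, where $aw$ is the difference quotient of $\bP(u)$. Both $w$ and $aw$ are locally bounded in $L^2_tH^{-1}_x$, uniformly in the increment. For $\phi\in C_c^\infty(\mathcal O)$, the function $\phi w$ solves \eqref{lin} on $\R^d$ with $b=g=G=0$ and $r=w\partial_t\phi-2\nabla\cdot(aw\nabla\phi)+aw\Delta\phi$. This forcing is bounded in $L^2_tH^{-2}_x$, so $\phi w$ is bounded in $L^2$ by \eqref{stab}. Hence $\nabla u\in L^2_{\rm loc}$, and $u$ is a weak solution of $\partial_tu=\nabla\cdot(\bP'(u)\nabla u)$. The claim is now the De Giorgi--Nash--Moser theorem for equations in divergence form with bounded, measurable, uniformly elliptic coefficients \cite[Chapter III]{LSU}.
\end{proof}

\section{A mean value inequality}

\begin{lemma}\label{lem:mean}
Let $p,P\in L^1(\cQ_{2r}(0,0))$ satisfy $0\le\lambda p\le P\le\Lambda p$, and $\partial_tp\le\Delta P$ in the sense of distributions. Then
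\[
\esup_{x\in B_r}\int_{-r^2}^{r^2}p(t,x)\dd t\le Cr^{-d}\int_{\cQ_{2r}(0,0)}p .
\]
\end{lemma}

\begin{proof}
By scaling let $r=1$. Choose $\theta_0,\dots,\theta_{2d}\in C_c^\infty((-4,4);[0,1])$ with $\theta_0=1$ on $(-1,1)$ and $\theta_{j+1}=1$ on the support of $\theta_j$. The nonnegative functions $g_j=\int\theta_jP\dd t$ satisfy
\[
-\Delta g_j\le\int\theta_j'\,p\dd t\le Cg_{j+1}\qquad\text{in }B_2 .
\]
Let $B'\Subset B\subset B_2$ be concentric balls. The difference between $g_j$ and the Green potential of $Cg_{j+1}$ in $B$ is subharmonic and at most $g_j$. The Green function is at most $C|x-y|^{1-d}$ in every dimension. So, for almost every $x\in B'$,
\[
g_j(x)\le C\|g_j\|_{L^1(B)}+C\int_B|x-y|^{1-d}g_{j+1}(y)\dd y .
\]
The kernel lies in $L^{2d/(2d-1)}_{\rm loc}$. By Young's inequality, each use of this estimate lowers the reciprocal of the integrability exponent by $1/(2d)$. After $2d$ steps on shrinking balls, we obtain $\|g_0\|_{L^\infty(B_1)}\le C\|g_{2d}\|_{L^1(B_2)}$.
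\end{proof}

\end{document}
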